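\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathsf{m}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{The Threshold Density of the Abelian Sandpile in Infinite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Abelian sandpile on $\Z^d$, $d\ge2$, started from independent heights equal to a constant $h$ plus a Poisson variable. We show that as $h\to-\infty$ the critical density for stabilization converges, exponentially fast, to the stationary density of the driven sandpile. This proves the conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle in infinite volume; it was known on each fixed finite graph. The local statistics of the final state converge as well. For $h=0$ we show that the critical density lies strictly between $d$ and $2d-1$, and that it is at most $2.24$ in the plane, where simulations give $2.1253$. As a by-product, the sandpile shift has a unique measure of maximal entropy.
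\end{abstract}
\maketitle

\section{The model and the main results}\label{s:intro}

The Abelian sandpile of Bak, Tang and Wiesenfeld \cite{BTW} is the original model of self-organized criticality. Each site of $\Z^d$ carries an integer height, and a site of height at least $2d$ \emph{topples} by passing one grain to each neighbour. Two densities are attached to this rule. In the \textbf{driven} system, grains are dropped at random in a large box and are lost through its boundary. The mean height settles at the \emph{stationary density} $\zeta_s$, which equals $17/8$ in the plane \cite{PPR,KW}. In the \textbf{fixed energy} system, nothing is added or lost. One starts from i.i.d.\ heights on all of $\Z^d$, and calls them \emph{stabilizable} if every site topples finitely often. For an integer $h\le0$, let $\zeta_c(h)$ be the supremum of those $\zeta$ for which heights with law $h+\mathrm{Poisson}(\zeta-h)$ are stabilizable.

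Dickman, Mu\~noz, Vespignani and Zapperi \cite{DMVZ} proposed that the driven system steers itself to the threshold of the fixed energy system. This predicts $\zeta_c=\zeta_s$. Simulations of Fey, Levine and Wilson \cite{FLW1,FLW2} on planar tori, with $h=0$, gave the threshold $2.125288$ instead: very close to $17/8$, but not equal to it. Poghosyan, Poghosyan, Priezzhev and Ruelle \cite{PPPR} then found, again numerically on large lattices, that the discrepancy becomes invisible when $h$ is lowered. Their conjecture, read as a statement about $h\to-\infty$, was proved by Levine \cite{Levine} \emph{for each fixed finite graph}. The physical question concerns the opposite order of limits. To our knowledge it has remained open, as has the more basic second problem below.

\medskip
\textbf{Problem 1.} Does $\zeta_c(h)\to\zeta_s$ as $h\to-\infty$? Does the same hold for the threshold density of a torus whose size is sent to infinity first?

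\medskip
\textbf{Problem 2.} The classical bounds \cite{FR,FMR} are $d\le\zeta_c(0)\le2d-1$. Are both of them strict for every $d\ge2$?

\medskip
We answer both in the affirmative. Throughout, $d\ge2$. Our main theorem applies to every height distribution with a finite mean. For a law $\mu$ on $\Z$ put
\[
\widehat\mu(\xi)=\sum_k\mu(k)e^{2\pi ik\xi},\qquad \beta(\mu)=\max_{\frac1{4d}\le\xi\le\frac12}|\widehat\mu(\xi)|.
\]

\begin{theorem}\label{main}
There are $C,c>0$, depending only on $d$, with the following property. Let the heights on $\Z^d$ be i.i.d.\ with law $\mu$ and finite mean $\zeta$. If $\zeta<\zeta_s-C\beta(\mu)^c$, they are almost surely stabilizable. If $\zeta>\zeta_s+C\beta(\mu)^c$, almost surely every site topples infinitely often.
\end{theorem}

On the torus $(\Z/N\Z)^d$, start from constant height $h$ and add grains one by one at independent uniform sites. Let $\zeta_\tau(h,N)$ be the expected density at the first time that toppling does not terminate.

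\begin{corollary}\label{cor:pppr}
There are $C,c>0$, depending only on $d$, such that for all $h\le0$,
\[
|\zeta_c(h)-\zeta_s|\le Ce^{-c|h|}\qquad\text{and}\qquad\limsup_{N\to\infty}|\zeta_\tau(h,N)-\zeta_s|\le Ce^{-c|h|}.
\]
\end{corollary}

The two systems agree in more than their density. Let $\nu$ be the infinite volume limit of the stationary law of the driven system. Let $\sigma_V$ be the result of stabilizing in $V=\{1,\dots,N\}^d$, with grains lost at the boundary.

\begin{theorem}\label{t:state}
Let $\phi$ be a bounded function of finitely many heights, and let $\phi_x$ be its translate by $x$. For initial law $h+\mathrm{Poisson}(\zeta-h)$,
\[
\lim_{h\to-\infty}\ \sup_{\zeta\ge0}\ \limsup_{N\to\infty}\Big|\frac1{|V|}\sum_x\E\,\phi_x(\sigma_V)-\nu(\phi)\Big|=0,
\]
where the sum is over those $x$ for which $\phi_x$ depends only on $V$.
\end{theorem}

In the stabilizable case the average tends, as $N\to\infty$, to the expectation of $\phi$ in the final configuration on $\Z^d$. When $\zeta<\zeta_s$, the missing mass sits at rare sites of very negative height. Our last theorem concerns the case $h=0$.

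\begin{theorem}\label{t:poisson}
There is an absolute constant $c_0>0$ such that $d<\zeta_c(0)\le2d-1-c_0\sqrt d$ for all $d\ge2$. On $\Z^2$,
\[
2<\zeta_c(0)\le2.24 .
\]
\end{theorem}

\begin{rem}
Theorem \ref{main} needs some hypothesis on $\mu$: heights in $\{0,2d-1\}$ are already stable, and their mean can be anything up to $2d-1$. At the other extreme, $\beta(\mu)=0$ for the laws
\[
\mu_\zeta(k)\propto(k-\zeta)^{-4}\sin^4\big(\pi(k-\zeta)/8d\big),\qquad\zeta\in\mathbb R.
\]
This follows from Poisson summation, which also shows that $\mu_\zeta$ has mean $\zeta$. For this family the threshold is exactly $\zeta_s$.
\end{rem}

\subsection{Background}
For models with random update rules, the prediction of \cite{DMVZ} is expected to be exact. For Activated Random Walk it was proved on the line by Hoffman, Johnson and Junge \cite{HJJ} (see also Forien \cite{Forien}), and on the complete graph by Junge, Kaufman and Meisel \cite{JKM}. The Abelian sandpile behaves differently because it has many conserved quantities and never forgets its initial state. The prediction is provably false for it on several graphs, among them the complete graph \cite{FLW2}.

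The conserved quantities are the characters of the sandpile group. Jerison, Levine and Pike \cite{JLP} used them to diagonalize the driven chain. Hough, Jerison and Levine \cite{HJL} used them to prove that $\zeta_c(0)<3$ in the plane, which is the best earlier bound we know. They also showed that the driven chain on the planar torus needs order $\log N$ grains per site to mix. This is the obstacle in Problem 1. Levine's renewal argument \cite{Levine} waits until the system is equidistributed on the sandpile group, and for fixed $h$ and large $N$ the threshold is reached long before that.

The measure $\nu$ was constructed by Athreya and J\'arai \cite{AJ} and by J\'arai and Redig \cite{JR}, using the correspondence with spanning trees of Majumdar and Dhar \cite{MD}. Schmidt and Verbitskiy \cite{SV} studied the sandpile as a $\Z^d$-shift. They proved that the measure of maximal entropy is unique for the dissipative model, and left the conservative model open. Corollary \ref{c:mme} below covers that case.

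\section{Definitions and setup}\label{s:setup}

Put $V=\{1,\dots,N\}^d$, $n=N^d$ and $\Lambda_k=[-k,k]^d\cap\Z^d$. A \textbf{domain} $T$ is either a finite subset of $\Z^d$, or a proper subset of the torus with vertex set $V$. All sites outside $T$ are glued into one \emph{sink}. For $w:T\to\mathbb R$, extended by zero, let
\[
L_Tw(x)=\sum_{y\sim x}\big(w(x)-w(y)\big),\qquad x\in T.
\]
A configuration $\sigma\in\Z^T$ is \emph{stable} if $\sigma\le2d-1$; negative heights are allowed. Its \emph{mass} is $\m(\sigma)=\sum_x\sigma(x)$. Two configurations are \emph{equivalent} if their difference lies in $L_T\Z^T$.

Write $\deg_A(x)$ for the number of neighbours of $x$ in $A$. A nonempty set $A\subset T$ is \emph{forbidden} for $\sigma$ if $\sigma(x)<\deg_A(x)$ for all $x\in A$. A stable configuration with no forbidden set is \textbf{recurrent}. Its heights are then nonnegative. The same definitions apply to any finite connected graph with a sink, with the degree of a vertex in place of $2d$.

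By Dhar \cite{Dhar}, every equivalence class contains exactly one recurrent configuration. So the set $\cR_T$ of recurrent configurations has $\det L_T$ elements, which is also the number of spanning trees. We write $\rho_T(\eta)$ for the recurrent configuration equivalent to $\eta|_T$. The stationary law of the driven system is the uniform measure $\pi_T$ on $\cR_T$. As $T\uparrow\Z^d$ it converges weakly to $\nu$ \cite{AJ,JR}, and $\zeta_s$ is the mean height under $\nu$.

\subsection{Key ideas and outline of the proofs}
Our strategy comes from the work of Basu, Ganguly and Hoffman \cite{BGH} on Activated Random Walk. They do not follow the dynamics. They fix a candidate for the \emph{odometer}, the number of topplings at each site, and use conservation of mass to turn it into local constraints on independent random inputs. They then sum over all candidates. This succeeds because the sum costs only a small exponential factor per unit volume, while an atypical final density costs a larger one.

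Here the toppling rule is deterministic, and the random input is the initial configuration. A candidate odometer and a candidate final configuration together determine every initial height. The sum over odometers is therefore explicit. In place of the left-to-right recursion of \cite{BGH}, which is special to the line, we evaluate it by Fourier inversion. The result is that no recurrent configuration is more likely than under $\pi_T$ by more than a factor $e^{\kappa n}$, where $\kappa\to0$ as $\beta(\mu)\to0$. This is far weaker than equidistribution, and unlike equidistribution it holds uniformly in the volume.

To use this bound we need atypical local statistics to be exponentially unlikely under $\pi_T$. The heights are not local functions of the associated spanning tree. We get around this by isolating many blocks that can be resampled independently, using the sets of descendants introduced for a single block in \cite{JR} (see also \cite{GJ}).

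\subsection{Organization of the paper}
In \S~\ref{s:abelian} we collect consequences of the Abelian property and state the key estimate, Lemma \ref{key}. From it we deduce Theorem \ref{main}, Corollary \ref{cor:pppr} and Theorem \ref{t:state}. The concentration bound for $\pi_T$ is proved in \S~\ref{s:blocks}, and the sum over odometers is carried out in \S~\ref{s:union}. Theorem \ref{t:poisson} is proved in \S~\ref{s:poisson}. Some questions are listed in \S~\ref{s:open}.

\section{Stabilization in finite volume}\label{s:abelian}

Topple the unstable sites of a domain $T$ until none is left. The odometer $u_T$ and the final configuration $\sigma_T=\eta-L_Tu_T$ do not depend on the order of topplings. By the \emph{least action principle} \cite{FLP}, $u_T$ is the smallest nonnegative integer function $w$ for which $\eta-L_Tw$ is stable. In particular it increases with $T$ and with $\eta$.

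On $\Z^d$ let $u=\lim_{T\uparrow\Z^d}u_T$. If $u(x)=\infty$, then the neighbours of $x$ receive infinitely many grains, so $u\equiv\infty$. By ergodicity, for i.i.d.\ heights either $u\equiv\infty$ almost surely, or $u$ is finite almost surely. The second case is the stabilizable one, and we then write $\sigma_\infty$ for the final configuration.

\subsection{Consequences of the Abelian property}
The next two lemmas are standard in substance; see \cite{Dhar,FMR}. We include proofs because our heights may be negative.

\begin{lemma}\label{l:rec}
{\rm(i)} A stable configuration $\sigma$ on a domain $T$ that is equivalent to $\eta$ satisfies $\m(\sigma)\le\m(\rho_T(\eta))$.

{\rm(ii)} If $T=\{x\in V:u_V(x)>0\}$, then $\sigma_V|_T=\rho_T(\eta)$.
\end{lemma}

\begin{proof}
(i) Write $\rho=\rho_T(\eta)$ and $\sigma=\rho-L_Tw$. Suppose that $\min w<0$, and let $A$ be the set of minimizers. For $x\in A$,
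\[
2d-1\ge\sigma(x)\ge\rho(x)+2d-\deg_A(x).
\]
So $A$ is forbidden for $\rho$, which is impossible. Hence $w\ge0$. The number $\m(L_Tw)$ is the sum of $w$ over the edges to the sink, so it is nonnegative.

(ii) Since $u_V$ vanishes off $T$, the configuration $\sigma_V|_T$ is equivalent to $\eta|_T$. Given a nonempty $A\subset T$, take the site $x\in A$ whose last toppling comes first. Its height is nonnegative after that toppling, and it later receives at least $\deg_A(x)$ grains. So $A$ is not forbidden.
\end{proof}

\begin{lemma}\label{l:mass}
Let $\eta$ be i.i.d.\ with finite mean $\zeta$, and let $T=\{x\in V:u_V(x)>0\}$.

{\rm(i)} If $\eta$ is stabilizable, then $\E\sigma_\infty(0)=\zeta$ and $\zeta\le\liminf_N\E\,\m(\rho_V(\eta))/n$.

{\rm(ii)} If it is not, then $\E|V\setminus T|=o(n)$ and $\zeta\ge\limsup_N\E\,\m(\rho_T(\eta))/n$.
\end{lemma}

\begin{proof}
(i) Topple all unstable sites of $\Z^d$ simultaneously, in rounds, and let $\eta_j$ be the configuration after $j$ rounds. By induction the toppling counts stay below $u$. Their limit stabilizes $\eta$, so it equals $u$ by the least action principle. Thus $\eta_j\to\sigma_\infty$ pointwise. Translation invariance gives $\E\eta_j(0)=\zeta$, and
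\[
\min\{\eta(0),0\}\le\eta_j(0)\le\max\{\eta(0),4d-1\}.
\]
By dominated convergence $\E\sigma_\infty(0)=\zeta$.

If $x+\Lambda_k\subset V$, then $u_{x+\Lambda_k}\le u_V\le u$. So $\P(\sigma_V(x)\ne\sigma_\infty(x))\to0$ as $k\to\infty$, uniformly over such $x$ and $V$. Both heights are at most $|\eta(x)|+2d$ in absolute value. Hence $\E\,\m(\sigma_V)/n\to\zeta$, and Lemma \ref{l:rec}(i) applies.

(ii) If $x+\Lambda_k\subset V$, then $\P(x\notin T)\le\P(u_{\Lambda_k}(0)=0)$, which tends to zero as $k\to\infty$. This gives the first claim. Mass can only leave $V$, and a site that does not topple can only gain grains. So by Lemma \ref{l:rec}(ii),
\[
\sum_{x\in V}\eta(x)\ge\m(\rho_T(\eta))+\sum_{x\in V\setminus T}\eta(x).
\]
The last sum has expectation $o(n)$, by uniform integrability.
\end{proof}

\subsection{Proofs of Theorem \ref{main}, Corollary \ref{cor:pppr} and Theorem \ref{t:state}}
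For a function $\phi:\Z^{\Lambda_r}\to[0,1]$ and a domain $T\subset V$, of either kind, put
\[
S_T(\sigma)=\sum_{x:\,x+\Lambda_r\subset T}\phi_x(\sigma).
\]
Here and below, inclusions of boxes are meant in $\Z^d$, without wrapping around the torus. The following estimate is proved in \S\S~\ref{s:blocks}--\ref{s:union}.

\begin{lemma}\label{key}
Fix $r\ge0$ and $\phi$ as above. There are $a,b>0$ such that for each $\e\in(0,1)$ there is $\delta>0$ with the following property. If $\eta$ is i.i.d.\ with law $\mu$ and $\beta(\mu)\le a\e^b$, then with probability tending to one as $N\to\infty$,
\[
|S_T(\rho_T(\eta))-\nu(\phi)n|\le\e n\quad\text{for all domains $T\subset V$ with }|V\setminus T|\le\delta n.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{key} with $r=0$ and $\phi(\sigma)=\sigma(0)/2d$, truncated to $[0,1]$. For suitable $C,c$ and every $\e>C\beta(\mu)^c$ we obtain $\delta>0$ such that, with probability tending to one,
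\begin{equation}\label{e:mass}
|\m(\rho_T(\eta))-\zeta_sn|\le\e n\quad\text{whenever }|V\setminus T|\le\delta n.
\end{equation}
(For $\e\ge2d$ this holds trivially.) Note that $0\le\m(\rho_T(\eta))\le2dn$.

If $\eta$ is stabilizable, take $T=V$ in \eqref{e:mass}. Lemma \ref{l:mass}(i) gives $\zeta\le\zeta_s+\e$. If it is not, take for $T$ the random set of toppled sites. This is allowed because \eqref{e:mass} holds for all $T$ at once. Lemma \ref{l:mass}(ii) gives $\zeta\ge\zeta_s-\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pppr}]
For $\mu=h+\mathrm{Poisson}(\zeta-h)$ with $\zeta\ge0$ we have
\begin{equation}\label{e:beta}
\beta(\mu)\le\exp\big(-|h|(1-\cos(\pi/2d))\big).
\end{equation}
Stabilizability is monotone in $\zeta$. So Theorem \ref{main} gives the first bound for large $|h|$, and the remaining values of $h$ are absorbed into $C$.

On the torus fix a site $z$ and let $T=V\setminus\{z\}$. By the least action principle, toppling terminates if and only if some nonnegative integer number of topplings at each site produces a stable configuration. Toppling every site once has no effect. We may therefore allow negative numbers of topplings and require the number at $z$ to be zero. The height at $z$ is then determined by conservation of mass. By Lemma \ref{l:rec}(i), toppling terminates if and only if
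\[
\sum_{x\in V}\eta(x)\le\m(\rho_T(\eta))+2d-1 .
\]
In particular the density $\Theta$ at the threshold lies in $[0,2d]$.

Now add grains in continuous time, at rate one per site. At time $\zeta-h$ the heights are i.i.d.\ with law $h+\mathrm{Poisson}(\zeta-h)$. Take $|h|$ large and $\e=Ce^{-c|h|}$. Apply \eqref{e:mass}, \eqref{e:beta} and the law of large numbers at $\zeta=\zeta_s\pm2\e$. With probability tending to one, toppling terminates at the earlier time and does not at the later one. Hence $\P(|\Theta-\zeta_s|>3\e)\to0$, and we take expectations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:state}]
We may assume that $\phi:\Z^{\Lambda_r}\to[0,1]$. Let $T$ be the set of toppled sites. We claim that, uniformly in $\zeta\ge0$,
\begin{equation}\label{e:untoppled}
\limsup_N\E|V\setminus T|/n\le C|h|^{-1/4}.
\end{equation}
By Lemma \ref{l:mass}(ii) only the stabilizable case needs proof, and there the left side equals $\P(u(0)=0)$.

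Let $J$ be the number of grains sent to the origin when every other site is stabilized and the origin is not allowed to topple. Then $J$ is independent of $\eta(0)$, and $\sigma_\infty(0)=\eta(0)+J$ on $\{u(0)=0\}$. Every atom of $\eta(0)$ has probability at most $|h|^{-1/2}$. So for $A\ge1$,
\[
\P\big(u(0)=0,\ \sigma_\infty(0)\ge-A\big)\le(A+2d)|h|^{-1/2}.
\]
The variable $2d-1-\sigma_\infty(0)$ is nonnegative and has mean at most $2d-1$. Hence $\P(\sigma_\infty(0)<-A)\le2d/A$. Taking $A=|h|^{1/4}$ proves \eqref{e:untoppled}.

Given $\e$, take $\delta$ from Lemma \ref{key}, decreased so that $|\Lambda_r|\delta\le\e$. Let $|h|$ be large. By \eqref{e:untoppled}, $|V\setminus T|\le\delta n$ with probability at least $1-\e$ for all large $N$. On this event $\sum_x\phi_x(\sigma_V)$ is within $\e n$ of $S_T(\rho_T(\eta))$, by Lemma \ref{l:rec}(ii). Now \eqref{e:beta} and Lemma \ref{key} finish the proof.
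\end{proof}

\section{Resampling the stationary state in blocks}\label{s:blocks}

The goal of this section is the following bound, which involves only the driven system.

\begin{lemma}\label{l:conc}
Fix $r\ge0$ and $\phi:\Z^{\Lambda_r}\to[0,1]$. There are $a',b'>0$ such that for each $\e\in(0,1)$ there is $\delta_0>0$ with
\[
\pi_T\big(|S_T-\nu(\phi)n|>\e n\big)\le\exp(-a'\e^{b'}n)
\]
for all large $N$ and all domains $T\subset V$ with $|V\setminus T|\le\delta_0n$.
\end{lemma}

We use three known facts about a uniform spanning tree $\tau$ of a domain $T$, with the sink included as a vertex.

\begin{enumerate}
\item[(T1)] Fix $R$. If $x+\Lambda_{R'}\subset T$, the law of $\tau$ on $x+\Lambda_R$ lies stochastically between the laws given by the wired and the free tree of $x+\Lambda_{R'}$. As $R'\to\infty$ both converge to the uniform spanning forest of $\Z^d$, all of whose trees have one end \cite{Pem,BLPS}. So the convergence of the law of $\tau$ on $x+\Lambda_R$ is uniform in $T$.
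\item[(T2)] In this forest, the probability that the origin has a descendant at distance $R$ is at most $CR^{-c}$. For $d\ge3$ see \cite{LMS}. For $d=2$, such a descendant forces two adjacent dual vertices near the origin to be at distance at least $R$ in the dual tree, and this distance has a polynomial tail \cite{BM}.
\item[(T3)] If $f$ is a $1$-Lipschitz function of the edge set, for the Hamming distance, then $\P(|f(\tau)-\E f(\tau)|\ge s)\le2\exp(-s^2/8|T|)$ \cite{PP}.
\end{enumerate}
Fact (T2) is needed only for the rates in our theorems. For convergence alone, one-endedness suffices.

\subsection{Burning with delays}
Let $H$ be a finite connected graph with a sink. Give each edge $e$ at the sink an integer \emph{delay} $t_e\ge0$, and fix an order on the edges at each vertex. Orient a spanning tree towards the sink. If the path from $y$ to the sink has $k$ edges and ends with $e$, put $D(y)=k+t_e$. For an edge $e$ at $y$, let $D_y(e)$ be the value of $D$ at its other end, or $t_e$ if that end is the sink. Define
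\begin{equation}\label{e:burn}
\sigma(y)=\#\{e:D_y(e)\ge D(y)\}+\operatorname{rank}(y).
\end{equation}
Here $\operatorname{rank}(y)\in\{0,1,\dots\}$ is the position of the parent edge of $y$ among the edges with $D_y(e)=D(y)-1$. With zero delays this is the bijection of \cite{MD}.

\begin{lemma}\label{l:burn}
For any delays, \eqref{e:burn} is a bijection from the spanning trees of $H$ to its recurrent configurations.
\end{lemma}

\begin{proof}
Clearly $\sigma$ is stable. Run the following process. At step $j\ge1$, an edge at $y$ is \emph{lit} if its other end burnt before step $j$, or if it is a sink edge with $t_e<j$. An unburnt vertex $y$ burns if $\sigma(y)$ is at least its number of unlit edges. We have
\[
\#\{e:D_y(e)\ge D(y)\}\le\sigma(y)<\#\{e:D_y(e)\ge D(y)-1\}.
\]
By induction on $j$, each $y$ therefore burns exactly at step $D(y)$. A vertex $y$ of a set $A$ that burns no later than the rest of $A$ has $\sigma(y)\ge\deg_A(y)$, so $\sigma$ is recurrent. The process recovers $D$ from $\sigma$, and the ranks then recover the tree. So the map is injective. The two sets have the same size.
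\end{proof}

\subsection{Independent blocks}
We realize $\sigma\sim\pi_T$ from a uniform spanning tree $\tau$ of $T$ by \eqref{e:burn}, with zero delays and with edges ordered by direction. Fix $R>r$. For $x$ with $x+\Lambda_R\subset T$, let $W_x$ be the set of vertices whose path to the sink meets $x+\Lambda_r$. Call $x$ \textbf{good} if $W_x\subset x+\Lambda_{R-1}$.

For a finite set $W\supset\Lambda_r$, define a graph $H_W$ on $W$ as follows. Keep the edges inside $W$, redirect the edges from $\Lambda_r$ to $W^c$ to a sink, and delete the other edges leaving $W$. The sites of $\Lambda_r$ keep degree $2d$. Let $\psi(W)$ be the mean of $\phi$ under the uniform recurrent configuration of $H_W$, and put $\psi(W)=0$ if $H_W$ is disconnected.

\begin{lemma}\label{l:indep}
Suppose that the boxes $x_i+\Lambda_R$ are disjoint and contained in $T$. Condition on the set $I$ of good indices, on the sets $W_{x_i}$ for $i\in I$, and on the parent edges of all vertices outside these sets. Then the variables $\phi_{x_i}(\sigma)$, $i\in I$, are independent, with means $\psi(W_{x_i}-x_i)$.
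\end{lemma}

\begin{proof}
Let $H_i$ be the translate by $x_i$ of $H_{W_{x_i}-x_i}$. Each $W_{x_i}$ is closed under taking descendants. So the path from a vertex outside these sets never enters them, and its depth is known. Inside $W_{x_i}$ the parent edges form a spanning tree of $H_i$, since a path can leave $W_{x_i}$ only from $x_i+\Lambda_r$.

Conversely, insert arbitrary spanning trees of the graphs $H_i$, $i\in I$. A path leaving $W_{x_i}$ steps to a vertex of $x_i+\Lambda_R$, which belongs to no other $W_{x_j}$, $j\in I$. So we get a spanning tree of $T$ with the same sets $W_{x_i}$. An index $j\notin I$ remains bad. Indeed, $x_j+\Lambda_r$ has a descendant on the boundary of $x_j+\Lambda_R$, and the path from that vertex is unchanged. Hence the trees of the graphs $H_i$ are conditionally independent and uniform.

Give each sink edge of $H_i$ the delay equal to the depth in $\tau$ of its outer endpoint. These delays are determined by the conditioning. With them, the function $D$ of $H_i$ is the depth in $\tau$. No edge at a site of $x_i+\Lambda_r$ was deleted, so at those sites \eqref{e:burn} gives the same heights in $H_i$ as in $T$. By Lemma \ref{l:burn}, these heights are distributed as in a uniform recurrent configuration of $H_i$.
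\end{proof}

\begin{proof}[Proof of Lemma \ref{l:conc}]
We introduce two functions of the edges of $\tau$ inside $x+\Lambda_R$.

Let $\widetilde W_x$ be the union of $x+\Lambda_r$ with those components of $\tau\setminus(x+\Lambda_r)$ that are contained in $x+\Lambda_{R-1}$. Put $A_x=\psi(\widetilde W_x-x)$. If $x$ is good, then $\widetilde W_x=W_x$.

Let $B_x$ be the indicator that $\tau$ has a self-avoiding path in $x+\Lambda_R$ which meets $x+\Lambda_r$ and has both ends on the boundary of $x+\Lambda_R$. If $x$ is not good, then $B_x=1$, as one sees by following the path from a distant descendant to the sink.

Put $\e'=\e/8$, and write $\E_\infty$ for expectation in the spanning forest of $\Z^d$. If $B_0=1$ there, some site of $\Lambda_r$ has a descendant at distance at least $R-r$. By (T2) we can choose $R\le C\e^{-C}$ with $\E_\infty B_0\le\e'$. Lemma \ref{l:indep} for a single block gives $|\pi_T(\phi_x)-\E A_x|\le\E B_x$. Letting $T\uparrow\Z^d$, we get $|\nu(\phi)-\E_\infty A_0|\le\e'$. By (T1) there is $R'\ge R$ such that
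\begin{equation}\label{e:deep}
\E B_x\le2\e',\qquad|\E A_x-\nu(\phi)|\le2\e'
\end{equation}
for all $x$ in the set $T^\circ=\{x:x+\Lambda_{R'}\subset T\}$. Choose $\delta_0$ so small that $|V\setminus T^\circ|\le\e'n$ for all large $N$. Then
\begin{equation}\label{e:three}
|S_T-\nu(\phi)n|\le\e'n+\Big|\sum_{x\in T^\circ\text{ good}}(\phi_x(\sigma)-A_x)\Big|+\sum_{x\in T^\circ}B_x+\Big|\sum_{x\in T^\circ}(A_x-\nu(\phi))\Big|.
\end{equation}

Split $T^\circ$ into its $M=(2R+1)^d$ residue classes modulo $2R+1$. Within a class the boxes $x+\Lambda_R$ are disjoint. To the first sum in \eqref{e:three}, restricted to a class, we apply Lemma \ref{l:indep} and Hoeffding's inequality. The other two sums, restricted to a class, are $1$-Lipschitz functions of the edge set, and we apply (T3). Each of these $3M$ sums is within $\e'n/M$ of its mean, except with probability $2\exp(-\e'^2n/8M^2)$. The first sum has mean zero. So by \eqref{e:deep}, the right side of \eqref{e:three} is at most $8\e'n$, except with probability $6M\exp(-\e'^2n/8M^2)$. Since $M\le C\e^{-C}$, the lemma follows.
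\end{proof}

Let $X\subset\{0,\dots,2d-1\}^{\Z^d}$ be the set of configurations with no finite forbidden set. The topological entropy of the shift on $X$ is (see \cite{SV})
\begin{equation}\label{e:H}
\mathsf H_d=\lim_{N\to\infty}\frac1n\log\det L_V=\int_{[0,1]^d}\log\sum_{i=1}^d(2-2\cos2\pi\theta_i)\,d\theta.
\end{equation}

\begin{corollary}\label{c:mme}
For $d\ge2$, $\nu$ is the only shift-invariant measure of maximal entropy on $X$.
\end{corollary}

\begin{proof}
Let $\nu'\ne\nu$ be an ergodic measure on $X$, and choose a local $\phi$ with $\nu'(\phi)\ne\nu(\phi)$. The restriction of a sample of $\nu'$ to $V$ is recurrent. By the ergodic theorem and Lemma \ref{l:conc}, with probability tending to one it lies in a set of at most $e^{-cn}\det L_V$ configurations, where $c>0$. So the entropy of $\nu'$ is at most $\mathsf H_d-c$. A subshift has a measure of maximal entropy, and almost every ergodic component of such a measure has maximal entropy. Each of these components must be $\nu$.
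\end{proof}

\section{Proof of Lemma \ref{key}}\label{s:union}

Fix a domain $T$ and $\sigma\in\cR_T$. The event $\rho_T(\eta)=\sigma$ says that some integer odometer $w$, possibly signed, leads from $\eta$ to $\sigma$. Conservation of mass at $x$ then forces $\eta(x)=\sigma(x)+L_Tw(x)$. Summing over the candidates $w$,
\[
\P(\rho_T(\eta)=\sigma)=\sum_{w\in\Z^T}\ \prod_{x\in T}\mu\big(\sigma(x)+L_Tw(x)\big).
\]
The characters of the finite group $\Z^T/L_T\Z^T$ are the maps $\sigma\mapsto e^{2\pi i\langle\xi,\sigma\rangle}$ with $\xi$ in
\[
\Xi_T=\big\{\xi\in[-\tfrac12,\tfrac12)^T:L_T\xi\in\Z^T\big\}.
\]
Fourier inversion on this group, as in \cite{JLP,HJL}, turns the sum over odometers into
\begin{equation}\label{e:fourier}
\P(\rho_T(\eta)=\sigma)=\frac1{\det L_T}\sum_{\xi\in\Xi_T}e^{-2\pi i\langle\xi,\sigma\rangle}\prod_{x\in T}\widehat\mu(\xi_x).
\end{equation}

\begin{lemma}\label{l:like}
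With $\kappa=4d\,\beta(\mu)^{1/(2d+1)}$, we have $\P(\rho_T(\eta)=\sigma)\le e^{\kappa|T|}\,\pi_T(\sigma)$ for every domain $T$ and every $\sigma\in\cR_T$.
\end{lemma}

\begin{proof}
An element $\xi\in\Xi_T$ is determined by $v=L_T\xi$, whose entries are integers in $[-2d,2d]$. If $v_x\ne0$, then $|\xi_y|\ge1/4d$ for $y=x$ or for some neighbour $y$ of $x$. One site $y$ can serve at most $2d+1$ sites $x$ in this way. Hence
\[
\prod_x|\widehat\mu(\xi_x)|\le\beta(\mu)^{|\operatorname{supp}v|/(2d+1)}.
\]
The sum of the right side over all $v\in\{-2d,\dots,2d\}^T$ is $(1+\kappa)^{|T|}$. Now use \eqref{e:fourier}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Put $\gamma=a'\e^{b'}$, with $a',b'$ from Lemma \ref{l:conc}. Choose $a,b$ so that $\beta(\mu)\le a\e^b$ implies $\kappa\le\gamma/2$. Choose $\delta\le\delta_0$ so small that at most $e^{\gamma n/4}$ sets $T\subset V$ satisfy $|V\setminus T|\le\delta n$. By Lemmas \ref{l:conc} and \ref{l:like}, for each of them the desired inequality fails with probability at most $e^{\kappa n-\gamma n}$. The total failure probability is at most $e^{-\gamma n/4}$.
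\end{proof}

\section{Poisson heights: proof of Theorem \ref{t:poisson}}\label{s:poisson}

In this section $\mu$ is Poisson with mean $\zeta$, and all domains are subsets of $\Z^d$.

\subsection{The lower bound}
For large $N$, fix a family of at least $n/5$ vertex-disjoint unit squares in $V$, each consisting of four sites. Call a square of the family \emph{full} for $\sigma\in\cR_T$ if it lies in $T$ and its four heights equal $2d-1$. Let $F(\sigma)$ be the number of full squares, and let $e(T)$ be the number of edges inside $T$. Then
\begin{equation}\label{e:full}
\m(\sigma)\ge e(T)+F(\sigma).
\end{equation}
Indeed, since there is no forbidden set, we can order $T$ so that each $\sigma(x)$ is at least the number of later neighbours of $x$. These numbers sum to $e(T)$. The last site of a full square has at most $2d-2$ later neighbours, and so contributes one more.

We show that full squares have positive density by a counting argument modelled on Kesten's pattern theorem \cite{Kesten}. All constants are uniform in $\zeta\in[d,d+1]$. Call a square \emph{tame} if $\eta\le A$ on it, where $A$ is so large that this has probability at least $9/10$. The event $\mathcal E$ that at least $n/6$ squares are tame has probability tending to one. Choose $p\in(0,1)$ with $\mu(j+i)\ge p\,\mu(j)$ for $0\le j\le A$ and $0\le i<2d$.

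Let $\e\le1/30$ and $k=\lfloor\e n\rfloor$. Fix $T$ with $|V\setminus T|\le n/30$, and put
\[
\mathcal E_T=\mathcal E\cap\{F(\rho_T(\eta))\le k\}.
\]
For $\eta\in\mathcal E_T$, at least $n/10$ tame squares lie in $T$ and are not full. So there are at least $(10\e)^{-k}$ ways to choose $k$ of them. For each choice, add to $\eta$ the grains needed to raise $\rho_T(\eta)$ to $2d-1$ on the chosen squares, and call the result $\eta'$. As a configuration on $V$, it is at least $p^{4k}$ times as likely as $\eta$.

Raising heights creates no forbidden set. So $\rho_T(\eta')$ is exactly $\rho_T(\eta)$ with the chosen squares filled, and it has at most $2k$ full squares. Consequently each $\eta'$ arises in at most $2^{2k}(2d)^{4k}$ ways: one specifies the chosen squares among the full ones, and the number of grains added at each of their sites. Summing over $\eta$ and over the choices,
\[
\P(\mathcal E_T)\,(10\e)^{-k}p^{4k}\le4^k(2d)^{4k}.
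\]
Fix $\e$ so small that this gives $\P(\mathcal E_T)\le e^{-k}$. Now take a union bound over $T$. For some $\delta>0$, with probability tending to one, $F(\rho_T(\eta))>k$ for all $T$ with $|V\setminus T|\le\delta n$.

Suppose that $\eta$ is not stabilizable, and let $T$ be the set of toppled sites. We have $e(T)\ge dn-2d|V\setminus T|-o(n)$. So \eqref{e:full} and Lemma \ref{l:mass}(ii) give $\zeta\ge d+\e$. Hence $\zeta_c(0)\ge d+\e$.

\subsection{The upper bound}
Here we need a sharper form of Lemma \ref{l:like}. We obtain it by summing over one site at a time, in the manner of \cite{BGH}. Let $\vartheta(s)=\sum_{k\in\Z}e^{-sk^2}$ and
\[
\kappa(\zeta)=\log(1+2e^{-3\zeta})+\log\vartheta\big(27\zeta e^{-2\mathsf H_d}\big).
\]

\begin{lemma}\label{l:sharp}
For all $\mathcal B\subset\cR_V$,
\[
\P(\rho_V(\eta)\in\mathcal B)^2\le|\mathcal B|\exp\big(-(\mathsf H_d-\kappa(\zeta)-o(1))n\big).
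\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, \eqref{e:fourier} and Parseval's identity, the left side is at most $|\mathcal B|\,Z/\det L_V$, where
\[
Z=\sum_{\xi\in\Xi_V}\prod_xe^{-2\zeta(1-\cos2\pi\xi_x)}.
\]
In view of \eqref{e:H}, it suffices to show that $Z\le e^{(\kappa(\zeta)+o(1))n}$.

On $[0,\frac13]$ we have $2(1-\cos2\pi y)\ge27y^2$. Indeed, $\sin(\pi y)/y$ is decreasing, and equality holds at $\frac13$. On $[\frac13,\frac12]$ we have $2(1-\cos2\pi y)\ge3+27(y-\frac13)^2$. Indeed, the left side is concave there, the right side is convex, and the inequality holds at both endpoints. Therefore
\begin{equation}\label{e:Z}
Z\le\sum_{s\in\{0,\pm1/3\}^V}e^{-3\zeta|\operatorname{supp}s|}\sum_{v\in\Z^V}\exp\big(-27\zeta\|L_V^{-1}v-s\|_2^2\big).
\end{equation}

Order $V$ lexicographically, by $\prec$. Let $b_x=L_V^{-1}\delta_x$, and let $b_x^*$ be the component of $b_x$ orthogonal to $\{b_y:y\prec x\}$. Then
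\[
\|L_V^{-1}v-s\|_2^2=\sum_x\|b_x^*\|_2^2\,(v_x+c_x)^2,
\]
where $c_x$ depends only on $s$ and on the $v_y$ with $y\succ x$. By Poisson summation, $\sum_ke^{-t(k+c)^2}\le\vartheta(t)$ for all real $c$. Summing over the $v_x$ in increasing order of $x$, we see that the inner sum in \eqref{e:Z} is at most $\prod_x\vartheta(27\zeta\|b_x^*\|_2^2)$.

It remains to bound $\|b_x^*\|_2$ from below. Let $w$ be supported on $\{y\in V:y\succeq x\}$, with $w(x)=1$. Since $\langle L_Vw,b_y\rangle=w(y)$, we have $\langle L_Vw,b_x^*\rangle=1$. So $\|b_x^*\|_2\ge1/\|L_Vw\|_2$. The choice $w=\delta_x$ gives a positive lower bound for every $x$.

For a better choice we use the Szeg\H{o} theorem of Helson and Lowdenslager \cite{HL}, in the form given in \cite[Chapter 8]{Rudin}. For an integrable $g\ge0$ on $[0,1]^d$, it states that
\[
\inf_w\int|\widehat w|^2g=\exp\int\log g,
\]
where $w$ ranges over finitely supported functions on $\{y\succeq0\}$ with $w(0)=1$. Take for $g$ the square of the symbol of the Laplacian $\Delta$ of $\Z^d$. Then $\inf_w\|\Delta w\|_2=e^{\mathsf H_d}$, and we may take $w$ real. Translating one nearly optimal $w$, we get for any $\e>0$ that $\|b_x^*\|_2\ge e^{-\mathsf H_d}-\e$ for all but $o(n)$ sites $x$. Since $\vartheta$ is continuous and decreasing, \eqref{e:Z} gives the claim.
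\end{proof}

Suppose now that $\eta$ is stabilizable, and put $s=2d-1-\zeta$. Then $s\ge0$ by Lemma \ref{l:mass}(i). For $q\in(0,1)$ and $\e>0$, the number of configurations in $\{0,\dots,2d-1\}^V$ of mass at least $(\zeta-\e)n$ is at most
\[
q^{-(s+\e)n}\,(1+q+\dots+q^{2d-1})^n.
\]
By Lemma \ref{l:mass}(i), the probability that $\rho_V(\eta)$ is such a configuration does not tend to zero. Lemma \ref{l:sharp} therefore gives, on letting $\e\to0$,
\begin{equation}\label{e:nec}
\log(1+q+\dots+q^{2d-1})+s\log(1/q)\ge\mathsf H_d-\kappa(\zeta)\qquad\text{for all }q\in(0,1).
\end{equation}

Take $d=2$, $\zeta=2.24$ and $q=1/2$. The left side of \eqref{e:nec} is $\log(15/8)+0.76\log2<1.1555$. We have $\mathsf H_2=4G/\pi=1.16624\ldots$, where $G$ is Catalan's constant. Hence $27\zeta e^{-2\mathsf H_2}>5.869$, and
\[
\kappa(2.24)\le2e^{-6.72}+\vartheta(5.869)-1<0.0081.
\]
The right side of \eqref{e:nec} thus exceeds $1.158$. This is a contradiction, so $\zeta_c(0)\le2.24$ on $\Z^2$.

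For general $d$ we may assume that $\zeta\ge d$. Concavity of the logarithm in \eqref{e:H} gives $\mathsf H_d\ge\log d$. Also $\vartheta(t)\le1+\sqrt{\pi/t}$. So
\[
e^{\kappa(\zeta)-\mathsf H_d}\le(1+2e^{-6})\Big(\frac1d+\sqrt{\frac{\pi}{27d}}\Big)\le\frac{1.06}{\sqrt d}.
\]
Take $q=s/(1+s)$ in \eqref{e:nec}, or let $q\to0$ if $s=0$. We obtain
\[
(1+s)\log(1+s)-s\log s\ge\log(\sqrt d/1.06)\ge\log(\sqrt2/1.06)>0.
\]
The left side vanishes at $s=0$, is continuous, and is at most $1+\log(1+s)$. Hence $s\ge c_0\sqrt d$ for an absolute constant $c_0>0$. This completes the proof of Theorem \ref{t:poisson}. \qed

\section{Concluding remarks and open questions}\label{s:open}

We have shown that the prediction of \cite{DMVZ} holds for the Abelian sandpile on $\Z^d$ up to an error controlled by the Fourier transform of the initial law. Our method bounds this error only from above. We close with three questions that it does not answer.

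\begin{enumerate}
\item \textbf{Is the discrepancy nonzero?} We do not prove that $\zeta_c(h)\ne\zeta_s$ for any $h$. In particular, the strict inequality $\zeta_c(0)>17/8$ suggested by \cite{FLW1} remains open.

\item \textbf{The exact rate.} The constant $c$ in Corollary \ref{cor:pppr} is far from optimal. It is natural to ask whether the true rate is the one that governs the spectral gap of the driven chain in \cite{HJL}.

\item \textbf{High dimensions.} On the complete graph the threshold density is asymptotically twice the stationary density \cite{FLW2}. Theorem \ref{t:poisson} leaves open the limit of $\zeta_c(0)/d$ as $d\to\infty$.
\end{enumerate}

\end{document}
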